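\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[top=25mm, bottom=20mm, left=30mm, right=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\br}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bzero}{\mathbf 0}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
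\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{An elementary proof of Velani's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chow and Yu recently proved Velani's conjecture on dyadic approximation in the middle-third Cantor set, together with its analogue for missing-digit measures in a prime base. We give a short, elementary proof of their theorem, valid for all multiplicatively independent bases. The main step is an induction in which a sparse digital expansion is cut in two at a long run of zeros. Linear forms in logarithms are not needed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Velani, Chow, and Yu}

Fix integers $p \ge 2$ and $d \ge 1$. Given a non-increasing function $\psi: \bN \to [0,1]$, put
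\[
\cA_k = \{ \bx \in \bR^d : \| p^k \bx \| < \psi(k) \},
\qquad
\cW_p(\psi,d) = \limsup_{k \to \infty} \cA_k.
\]
Motivated by a question of Mahler \cite{Mah1984}, Levesley, Salp and Velani \cite{LSV2007} showed that the Cantor measure of $\cW_3(\psi,1)$ is $0$ or $1$ according as $\sum_k \psi(k)^{\log 2/\log 3}$ converges or diverges. Velani conjectured that for $\cW_2(\psi,1)$ the deciding series is $\sum_k \psi(k)$, just as for Lebesgue measure. After partial results in \cite{ABCY2023, ACY2023, Bak2025, Ban, DLWW}, the conjecture was settled by Chow and Yu. Their main result \cite[Theorem 1.4]{CY} is the case of the following theorem in which $q$ is a prime not dividing $p$. Missing-digit measures are defined in \S \ref{missing}.

\begin{thm}
\label{MainThm}
Let $p \ge 2$ and $q \ge 3$ be multiplicatively independent integers, and let $\mu$ be an affinely irreducible missing-digit measure on $[0,1]^d$ in base $q$. Then, for every non-increasing $\psi: \bN \to [0,1]$,
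\[
\mu(\cW_p(\psi, d)) =
\begin{cases}
0, &\text{if } \sum_{k=1}^\infty \psi(k)^d < \infty \\
1, &\text{if } \sum_{k=1}^\infty \psi(k)^d = \infty.
\end{cases}
\]
\end{thm}

Our aim is a simple proof. The wider range of bases, which was predicted in \cite[\S 1.4.1]{CY}, is a by-product.

\subsection{Existing and new methods}

Take $d=1$ for this discussion. The coefficient $\hat \mu(n)$ decays exponentially in the number of non-zero digits of a fixed multiple of $n$, written in base $q$ with balanced digits. Estimates of this kind go back to Cassels \cite{Cas1959} and Schmidt \cite{Sch1960}, and were brought to the present problem in \cite{ACY2023}. The task is therefore to show that the integers $p^k t$, with $Q < k \le 2Q$ and $0 < |t| \le Q^{O(1)}$, seldom have as few as $O(\log Q)$ non-zero digits.

Chow and Yu observed that such an integer contains long constant runs of digits, their `empty carriages', and that multiplication by a moderate power of $p$ does not carry across them. We owe this starting point to them. They fix $t$, and produce many runs using Stewart's theorem \cite{Ste1980}, which rests on linear forms in logarithms. They follow the digits beside each run using the order of $p$ modulo powers of $q$ and an Erd\H{o}s--Kahane count, and they apply Stewart's theorem again to the exponents that remain.

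We use a single run, and let $t$ vary with $k$. If $p^k t$ and $p^{k'} t'$ are both sparse and $k'$ is close to $k$, then the two expansions share a run of zeros. Cutting there divides both integers \emph{in the same ratio}. One of the two pieces has at most half of the non-zero digits, so we face the original problem with half as many digits. After $O(\log \log Q)$ steps there are none left. This halving induction is the new ingredient, and it replaces all of the arithmetic input listed above.

The outcome is one set of $Q^{o(1)}$ bad exponents that serves for every $t$. As in \cite{ABCY2023, Bak2025}, good and bad exponents are then treated separately. In the convergence theory, the bad ones are so few that a crude bound $\mu(\cA_k) \ll \psi(k)^\kappa$ disposes of them. In the divergence theory we discard them. Following \cite{CY}, we distinguish close pairs of exponents from distant ones, and handle the latter through leading digits. For us, both cases lead to the same pointwise Fourier bound, and a standard variance calculation then gives full measure. Thus the localisation argument, the zero--full law and the imported Lebesgue overlap estimates of \cite{CY} are not needed either. Nothing is assumed beyond textbook Fourier analysis and measure theory.

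\subsection{Uniform Fourier decay along a lacunary sequence}

The following special case of our main estimate suffices for the convergence theory. The general form is Theorem \ref{Decay2}.

\begin{thm}
\label{Decay}
Let $p,q,\mu$ be as in Theorem \ref{MainThm}, let $\eps > 0$, and let $1 \le H \le Q$. Then all but $O(HQ^\eps)$ integers $k \in (Q,2Q]$ satisfy
\[
|\hat \mu(p^k \bt)| \le Q^{-3} \qquad (\bt \in \bZ^d, \quad 0 < |\bt| \le p^H).
\]
\end{thm}

This says nothing about the exceptional $k$. In particular, we do not reprove the summability of $|\hat \mu(2^k)|^\sigma$ for the Cantor measure \cite[Corollary 1.7]{CY}.

\subsection*{Notation}

We write $|\bx|$ for the supremum norm, $\| \bx \|$ for the distance to $\bZ^d$ in that norm, and $e(z) = e^{2\pi i z}$. From now on, $p,q,\mu$ are as in Theorem \ref{MainThm}. The constants implied by $O$, $\ll$ and $\gg$, and the meaning of `large', may depend on $p,q,d,\mu,\eps$ and $\psi$, but on nothing else.

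\section{Preparation}

\subsection{Fourier analysis}

For $0 < \delta \le 1/2$, we use the $\bZ^d$-periodic tent function
\[
F_\delta(\bx) = \prod_{i=1}^d \max \{ 0, 1 - \| x_i \| / \delta \}
= \sum_{\bt \in \bZ^d} \hat F_\delta(\bt) e(\bt \cdot \bx).
\]
Its coefficients satisfy
\begin{equation}
\label{tent1}
0 \le \hat F_\delta(\bt) \le \hat F_\delta(\bzero) = \delta^d,
\qquad
\sum_{\bt} \hat F_\delta(\bt) = F_\delta(\bzero) = 1
\end{equation}
and, for $m \in \bN$,
\begin{equation}
\label{tent2}
\sum_{|\bt| > m} \hat F_\delta(\bt) \ll \frac1{\delta m},
\qquad
\sum_{\bt \ne \bzero} \hat F_\delta(m \bt) \ll \frac1m.
\end{equation}
Indeed, if $d = 1$ and $t \ne 0$ then
\[
\hat F_\delta(t) = \delta \left( \frac{\sin \pi \delta t}{\pi \delta t} \right)^2
\le \min \left\{ \delta, \frac1{\delta t^2} \right\},
\]
and the right-hand side is non-increasing in $|t|$, with integral $4$ over $\bR$. For general $d$ the coefficients factorise; apply the one-dimensional case of \eqref{tent2} to a largest co-ordinate of $\bt$, and sum freely over the others.

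\subsection{Missing-digit sets and measures}
\label{missing}

Let $\cD \subseteq \{ 0, 1, \ldots, q-1 \}^d$. Let $\ba^{(1)}, \ba^{(2)}, \ldots$ be independent random elements of $\cD$, each taking the value $\ba \in \cD$ with probability $\rho_{\ba} > 0$. The law $\mu$ of $\sum_{j \ge 1} \ba^{(j)} q^{-j}$ is a \emph{missing-digit measure}, and its support is a \emph{missing-digit set}. They are \emph{affinely irreducible} if this set lies in no affine hyperplane. In that case $\# \cD \ge 2$, and
\begin{equation}
\label{irreducible}
\text{for each } \bt \ne \bzero \text{ there exists } \bv \in \cD - \cD \text{ with } \bv \cdot \bt \ne 0,
\end{equation}
since otherwise $\bt \cdot \bx$ would be constant on the support. By independence,
\begin{equation}
\label{product}
\hat \mu(\bxi) := \int e(-\bxi \cdot \bx) \dd \mu(\bx)
= \prod_{j \ge 0} \sum_{\ba \in \cD} \rho_{\ba} \, e(-\ba \cdot \bxi / q^{j+1}).
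\end{equation}

\begin{lem}[Crude bound]
\label{crude}
There exists $\kappa > 0$ such that
\[
\mu \{ \bx : \| p^k \bx \| < \delta \} \ll \delta^\kappa
\qquad (k \in \bN, \quad \delta \ge 0).
\]
\end{lem}

\begin{proof}
Define $\kappa > 0$ by $q^{-\kappa} = \max_{\ba} \rho_{\ba}$. We may suppose that $0 < 4\delta \le q^{-2}$. Let $r \in \bN$ be maximal with $4 \delta \le q^{-r-1}$, and let $m \in \bN$ satisfy $q^{m-1} < 2p^k \le q^m$. Condition on all digits except $\ba^{(m+1)}, \ldots, \ba^{(m+r)}$. Two different choices of these $r$ digits give points with $\bx - \bx' = q^{-m-r} \bz$, where $\bz \in \bZ^d$ and $0 < |\bz| < q^r$. Hence
\[
2 \delta < |p^k \bx - p^k \bx'| < 1/2.
\]
So at most one choice has $\| p^k \bx \| < \delta$, and its probability is at most $q^{-\kappa r} \ll \delta^\kappa$.
\end{proof}

\subsection{Tools for sparse expansions}

Every $n \in \bZ$ has a unique finite \emph{balanced expansion}
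\[
n = \sum_{j \ge 0} b_j q^j, \qquad b_j \in \bZ \cap (-q/2, q/2].
\]
Indeed, $b_0$ is determined by $n$ modulo $q$, and $|(n-b_0)/q| < |n|$ if $n \ne 0$. We call $b_j$ the \emph{digit of $n$ in position $j$}, and put
\[
n_{<j} = \sum_{i<j} b_i q^i,
\qquad
w_\ell(n) = \# \{ j \ge \ell : b_j \ne 0 \} \quad (\ell \in [0,\infty)).
\]
The \emph{weight} of $n$ is $w_0(n)$. The integer $n - n_{<j}$ has weight $w_j(n)$, and $n_{<j}$ has weight $w_0(n) - w_j(n)$. Since $q \ge 3$,
\begin{equation}
\label{tail}
n_{<j} \equiv n \pmod{q^j},
\qquad
|n_{<j}| \le \frac q2 \cdot \frac{q^j-1}{q-1} < \frac34 q^j.
\end{equation}

\begin{lem}[Fourier decay from non-zero digits]
\label{digits}
There exists $c > 0$, depending only on $q$ and $\mu$, with the following property. If $\bxi \in \bR^d$, $\bv \in \cD - \cD$, $n \in \bZ$ and $\ell \ge 0$ satisfy $|\bv \cdot \bxi - n| \le q^\ell/8$, then
\[
|\hat \mu(\bxi)| \le \exp(-c\, w_\ell(n)).
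\]
\end{lem}

\begin{proof}
Suppose $j \ge \ell$ and $b_j \ne 0$. By \eqref{tail},
\[
\left\| \frac{\bv \cdot \bxi}{q^{j+1}} \right\|
\ge \left\| \frac{b_j}{q} \right\| - \frac3{4q} - \frac1{8q}
\ge \frac1{8q}.
\]
Write $\bv = \ba - \ba'$ with $\ba, \ba' \in \cD$, necessarily distinct. The factor indexed by $j$ in \eqref{product} then has modulus at most
\[
1 - \rho_{\ba} - \rho_{\ba'} + |\rho_{\ba} + \rho_{\ba'} e(1/(8q))| < 1.
\]
There are finitely many pairs $\ba, \ba'$, and no factor has modulus exceeding $1$.
\end{proof}

A \emph{gap} of a non-zero integer $n$ is a block $\cJ$ of consecutive positions in which all digits of $n$ vanish. The rational number
\[
\theta(n,\cJ) = n_{<j}/n \qquad (j \in \cJ)
\]
does not depend on $j$. It is not $0$ if $n$ has a non-zero digit below $\cJ$, and it is not $1$ if $n$ has a non-zero digit above $\cJ$. The next lemma is a symmetric form of the carrying observation in \cite{CY}. The same gap principle is familiar for lacunary polynomials \cite{CKS1999, Len1999}.

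\begin{lem}[Cutting at a gap]
\label{cut}
Let $g, W \in \bN$, and let $m,m',n,n'$ be non-zero integers with
\[
mn = m'n', \qquad |m| + |m'| \le q^g.
\]
Let $\cJ$ be a gap of $n$, of length at least $(W+1)g$, in which $n'$ has at most $W$ non-zero digits. Then $n'_{<j} = \theta(n,\cJ)\, n'$ for some $j \in \cJ$.
\end{lem}

\begin{proof}
By the pigeonhole principle, $\cJ$ contains a gap $\{ j, \ldots, j+g-1 \}$ of $n'$. Then $n_{<j} \equiv n$ and $n'_{<j} \equiv n'$ modulo $q^{j+g}$, so $q^{j+g}$ divides $m n_{<j} - m' n'_{<j}$. By \eqref{tail}, this integer is less than $q^{j+g}$ in absolute value. Hence $m n_{<j} = m' n'_{<j}$, and we divide by $mn = m'n'$.
\end{proof}

\subsection{Using multiplicative independence}

The hypothesis on $p$ and $q$ enters only through the following lemma. In the setting of \cite{CY}, one can take $\nu$ to be the valuation at any prime factor of $p$.

\begin{lem}
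\label{valuation}
There is a homomorphism $\nu: \bQ^\times \to \bZ$ such that $\nu(q) = 0$, $\nu(p) \ne 0$, and $|\nu(n)| \ll \log |n|$ for all non-zero integers $n$.
\end{lem}

\begin{proof}
The vectors of exponents in the prime factorisations of $p$ and $q$ are not proportional. So there are two primes whose valuations $\nu_1, \nu_2$ satisfy $\nu_2(q) \nu_1(p) \ne \nu_1(q) \nu_2(p)$. Take $\nu = \nu_2(q) \nu_1 - \nu_1(q) \nu_2$.
\end{proof}

\section{Main technical estimate}

Let $1 \le H \le M \le Q$. Call an integer $k \in (Q,2Q]$ \emph{$(H,M)$-good} if
\[
|\hat \mu(p^k \bt + \br)| \le Q^{-3}
\qquad (\bt, \br \in \bZ^d, \quad 0 < |\bt| \le p^H, \quad |\br| \le p^{k-M}),
\]
and \emph{$(H,M)$-bad} otherwise. Theorem \ref{Decay} follows from the case $M = Q$ of the next result.

\begin{thm}
\label{Decay2}
For any $\eps > 0$, the number of $(H,M)$-bad integers in $(Q,2Q]$ is $O(Q^{1+\eps} H/M)$.
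\end{thm}

For the proof, we may take $Q$ to be large. With $c$ as in Lemma \ref{digits}, put
\[
W = \lceil 3c^{-1} \log Q \rceil, \qquad R = (\log Q)^3.
\]
A \emph{multiplier} is an integer $t$ with $0 < |t| \le dq p^H$.

We will apply Lemma \ref{cut} twice, each time to integers of the form
\begin{equation}
\label{pair}
n = \alpha p^k t, \qquad n' = \alpha p^{k'} t', \qquad 0 \le k - k' \le \Delta,
\end{equation}
where $\alpha \in \bQ^\times$, $\Delta \ge H$, and $t,t'$ are multipliers. Since $t'n = (p^{k-k'} t) n'$, we can take $g \ll \Delta$, and then $(W+1)g \ll \Delta \log Q$. Each time, we will find a gap of $n$ of length $\gg R\Delta/W \gg \Delta (\log Q)^2$. This is long enough, because $Q$ is large.

\subsection{Halving stage}

For $\alpha \in \bQ^\times$ and real $V > 0$, let $\cE(\alpha,V)$ be the set of integers $k \in (Q,2Q]$ such that, for some multiplier $t$, the number $\alpha p^k t$ is an integer of weight at most $V$. We call this integer a \emph{witness} for $k$. Put
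\[
N(V) = \max_{\alpha \in \bQ^\times} \# \cE(\alpha,V).
\]
Witnesses are non-zero, so $N(V) = 0$ for $V < 1$.

\begin{lem}[Halving]
\label{halving}
If $1 \le V \le W$ then $N(V) \le R^2 (H + N(V/2))$.
\end{lem}

\begin{proof}
Fix $\alpha$, and put $k_0 = -\nu(\alpha)/\nu(p)$, with $\nu$ as in Lemma \ref{valuation}. There are $O(RH)$ integers $k$ with $|k - k_0| < RH$. Every other $k \in (Q,2Q]$ lies in a range
\[
R \Delta \le |k - k_0| < 2R\Delta, \qquad \Delta \in \{ H, 2H, 4H, \ldots \}.
\]
Only $O(\log Q)$ of these ranges occur, as $|k-k_0|$ varies by at most $Q$. Divide each of them into $O(R)$ intervals $\cI$ of length at most $\Delta$. This makes $O(R \log Q)$ intervals in total, so it suffices to show that each contains at most $2N(V/2)$ elements of $\cE(\alpha,V)$.

Let $k$ be the largest element of $\cE(\alpha,V) \cap \cI$, if there is one, and let $n = \alpha p^k t$ be a witness for it. Then
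\[
|\nu(n)| = |(k-k_0) \nu(p) + \nu(t)| \ge R\Delta - O(H) \gg R \Delta.
\]
Let the lowest and highest non-zero digits of $n$ be in positions $i$ and $i+L-1$. Then $n/q^i$ is an integer of absolute value less than $q^L$, so $|\nu(n)| = |\nu(n/q^i)| \ll L$. Thus $L \gg R\Delta$. Since $n$ has weight at most $W$, it has a gap $\cJ$ of length $\gg R\Delta/W$ with non-zero digits on both sides. In particular, $\theta = \theta(n,\cJ)$ is neither $0$ nor $1$.

Now take any $k' \in \cE(\alpha,V) \cap \cI$, with witness $n' = \alpha p^{k'} t'$. We are in the situation \eqref{pair}, and Lemma \ref{cut} provides $j$ such that
\[
\theta \alpha p^{k'} t' = n'_{<j},
\qquad
(1-\theta) \alpha p^{k'} t' = n' - n'_{<j}.
\]
These are integers whose weights sum to at most $V$, so one of them has weight at most $V/2$. As $\theta$ does not depend on $k'$, we conclude that
\[
\cE(\alpha,V) \cap \cI \subseteq \cE(\theta \alpha, V/2) \cup \cE((1-\theta)\alpha, V/2).
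\qedhere
\]
\end{proof}

Applying Lemma \ref{halving} a total of $\lfloor \log_2 W \rfloor + 1$ times gives
\begin{equation}
\label{count}
N(W) \le H R^{O(\log W)} \le H \exp(O((\log \log Q)^2)).
\end{equation}

\subsection{Truncation stage}

Define $\ell(k) > 0$ by $q^{\ell(k)} = 8dq p^{k-M}$. Suppose $k$ is $(H,M)$-bad, with offending frequency $\bxi = p^k \bt + \br$. By \eqref{irreducible}, there exists $\bv \in \cD - \cD$ for which $t = \bv \cdot \bt$ is a multiplier. We have $|\bv \cdot \bxi - p^k t| = |\bv \cdot \br| \le q^{\ell(k)}/8$, so Lemma \ref{digits} yields
\begin{equation}
\label{top}
w_{\ell(k)}(p^k t) \le W.
\end{equation}
This constrains only the leading digits of $p^k t$. One more cut will remove the others.

Theorem \ref{Decay2} is trivial if $M < RH$, so assume that $\Delta := M/R \ge H$. Divide $(Q,2Q]$ into $O(QR/M)$ intervals $\cI$ of length at most $\Delta$. Let $k$ be the largest bad integer in $\cI$, if there is one, and let $n = p^k t$ be as in \eqref{top}. As $|n| \ge p^k$, the position of the highest non-zero digit of $n$ exceeds $\ell(k)$ by at least $M \log_q p - O(1) \gg R \Delta$. By \eqref{top}, between position $\ell(k)$ and that digit there is a gap $\cJ$ of length $\gg R\Delta/W$. Put $\theta = \theta(n,\cJ) \ne 1$.

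Take any bad $k' \in \cI$, with $n' = p^{k'} t'$ as in \eqref{top}. Since $\ell(k') \le \ell(k)$, we have $w_{\ell(k)}(n') \le W$. We are in the situation \eqref{pair} with $\alpha = 1$, and Lemma \ref{cut} provides $j \ge \ell(k)$ such that
\[
(1-\theta) p^{k'} t' = n' - n'_{<j}.
\]
This is an integer of weight $w_j(n') \le W$, so $k' \in \cE(1-\theta, W)$. Hence each $\cI$ contains at most $N(W)$ bad integers. By \eqref{count}, their total number is
\[
\ll \frac{QR}{M} N(W) \ll \frac{Q^{1+\eps} H}{M},
\]
and Theorem \ref{Decay2} is proved.

\subsection{Frequencies with two terms}

\begin{cor}
\label{two}
For every large integer $Q$, there is a set $\cG_Q$ of at least $Q/2$ integers in $(Q,2Q]$ with the following property. If $k \in \cG_Q$ and $1 \le j \le k$, and if $\bs, \bt \in \bZ^d$ satisfy $0 < |\bs|, |\bt| \le Q^5$ and $p^j \bs + p^k \bt \ne \bzero$, then
\[
|\hat \mu(p^j \bs + p^k \bt)| \le Q^{-3}.
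\]
\end{cor}

\begin{proof}
Put $h = 5 \log_p Q$ and $m = \lfloor \sqrt Q \rfloor$. Let $\cG_Q$ consist of the integers $k \in (Q+2m, 2Q]$ such that $k$ is $(h,m)$-good and $k - 2m$ is $(3m,Q)$-good. By Theorem \ref{Decay2}, this omits only $O(Q^{2/3})$ integers of $(Q,2Q]$.

If $j \le k-2m$, then $|p^j \bs| \le p^{k-2m+h} \le p^{k-m}$, and we use that $k$ is $(h,m)$-good. If $j > k - 2m$, then $p^j \bs + p^k \bt = p^{k-2m} \bu$, where $\bu \in \bZ^d$ and $0 < |\bu| \le 2p^{2m+h} \le p^{3m}$, and we use that $k-2m$ is $(3m,Q)$-good.
\end{proof}

\section{Convergence theory}
\label{conv}

Suppose that $\sum_k \psi(k)^d < \infty$. By monotonicity, $\psi(Q) \ll Q^{-1/d}$.

\subsection{First moment estimate}

Let $Q$ be a large integer, so that
\[
\delta := 2\psi(Q) + Q^{-2} \le 1/2.
\]
For $k \in (Q,2Q]$, we have $F_\delta(p^k \bx) \ge 2^{-d}$ on $\cA_k$. Apply Theorem \ref{Decay} with $p^H = Q^5$. If $k$ is not exceptional then, by \eqref{tent1} and \eqref{tent2},
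\[
\mu(\cA_k) \le 2^d \sum_{\bt} \hat F_\delta(\bt) |\hat \mu(p^k \bt)|
\ll \delta^d + Q^{-3} + \frac1{\delta Q^5}
\ll \psi(Q)^d + Q^{-2}.
\]
There are $O(Q^{\kappa/(2d)})$ exceptional $k$, and for each of them Lemma \ref{crude} gives $\mu(\cA_k) \ll \psi(Q)^\kappa \ll Q^{-\kappa/d}$. Therefore
\begin{equation}
\label{first}
\sum_{Q < k \le 2Q} \mu(\cA_k) \ll Q \psi(Q)^d + Q^{-1} + Q^{-\kappa/(2d)}.
\end{equation}

\subsection{Proof of Theorem \ref{MainThm}, convergent part}

By Cauchy's condensation test, the right-hand side of \eqref{first} is summable as $Q$ runs over the powers of two. Hence $\sum_k \mu(\cA_k) < \infty$, and $\mu(\cW_p(\psi,d)) = 0$ by the first Borel--Cantelli lemma.

\section{Divergence theory}
\label{div}

Suppose that $\sum_k \psi(k)^d = \infty$, and put $\delta_k = \psi(k)/2$. Let $\cG$ be the set of $k$ that lie in $\cG_Q$ for some large power of two $Q$ and satisfy $\delta_k \ge k^{-2}$. By monotonicity, $\sum_{k \in \cG_Q} \delta_k^d \ge (Q/2) \delta_{2Q}^d$. The terms with $\delta_k < k^{-2}$ have a finite sum, so the condensation test shows that
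\[
S_K := \sum_{k \in \cG, \ k \le K} \delta_k^d \to \infty \qquad (K \to \infty).
\]

\subsection{Second moment estimate}

For $k \in \cG$, put
\[
f_k(\bx) = F_{\delta_k}(p^k \bx) - \delta_k^d
= \sum_{\bt \ne \bzero} \hat F_{\delta_k}(\bt) e(p^k \bt \cdot \bx).
\]

\begin{lem}
\label{second}
If $j,k \in \cG$ and $j \le k$, then
\[
\left| \int f_j f_k \dd \mu \right| \ll p^{j-k} \delta_k^d + k^{-3}.
\]
\end{lem}

\begin{proof}
Let $Q$ be the power of two with $k \in \cG_Q$, so that $\delta_j, \delta_k \ge (2Q)^{-2}$. The left-hand side is at most
\[
\sum_{\bs, \bt \ne \bzero} \hat F_{\delta_j}(\bs) \hat F_{\delta_k}(\bt) \, |\hat \mu(p^j \bs + p^k \bt)|.
\]
We estimate this using \eqref{tent1} and \eqref{tent2}. The terms with $p^j \bs + p^k \bt = \bzero$ contribute at most
\[
\delta_k^d \sum_{\bt \ne \bzero} \hat F_{\delta_j}(-p^{k-j} \bt) \ll p^{j-k} \delta_k^d.
\]
Those with $|\bs| > Q^5$ or $|\bt| > Q^5$ contribute $O(Q^2/Q^5)$. By Corollary \ref{two}, the rest contribute at most $Q^{-3}$.
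\end{proof}

\subsection{Proof of Theorem \ref{MainThm}, divergent part}

For large $K$, let
\[
Z_K = \frac1{S_K} \sum_{k \in \cG, \ k \le K} f_k.
\]
Summing the bound of Lemma \ref{second} over $j$ and $k$ gives
\[
\int Z_K^2 \dd \mu \ll \frac{S_K + 1}{S_K^2} \to 0.
\]
If $\bx \notin \cW_p(\psi,d)$, then $F_{\delta_k}(p^k \bx) = 0$ for all but finitely many $k \in \cG$, and so $Z_K(\bx) \to -1$. By Fatou's lemma, the set of such $\bx$ is $\mu$-null. Thus $\mu(\cW_p(\psi,d)) = 1$, and Theorem \ref{MainThm} is proved.

\begin{rem}
Translating $F_\delta$ changes neither its mean nor the moduli of its Fourier coefficients, and the proof of Lemma \ref{crude} applies to a target with any centre. The same argument therefore proves Theorem \ref{MainThm} with $\| p^k \bx - \by_k \|$ in place of $\| p^k \bx \|$, for any sequence $(\by_k)$ in $\bR^d$. This includes the monotonic case of Baker's conjecture \cite[Conjecture 1.2]{Bak2025}.
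\end{rem}

\end{document}
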